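# Many-body localization at all energies for generic strongly disordered spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generic strongly disordered spin-½ chain is many-body localized at all energies, uniformly in its length, with no assumption on level statistics. Almost surely the Hamiltonian is diagonalized by a quasi-local unitary, the dynamics has a logarithmic light cone in operator norm, and every eigenstate obeys an area law. "Generic" means that every coupling has an independent random part. For a coupling of range $n$ this part may be as small as $\exp(-\gamma^{-c}-n^{4/3})$, where $\gamma\ll1$ measures the interaction relative to the disorder.

## 1. Introduction

### 1.1 Model and results

Let $\Lambda\subset\mathbb Z$ be a finite interval with a spin $\mathbb C^2$ at each site, and let $Z_x$ be the third Pauli matrix at $x$. "Diagonal" refers to the joint eigenbasis $|\sigma\rangle$ of the $Z_x$. A *Pauli string* $P\ne1$ is a tensor product of Pauli matrices and identities. Let $I(P)$ be the smallest interval containing its support, and let $|P|$ be the number of sites of $I(P)$. We consider
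$$H=\sum_{I(P)\subset\Lambda}g_P\,P,$$
where the $g_P$ are independent and uniform on $[c_P-a_P,c_P+a_P]$. We assume:

* **(H1) Random fields.** $a_{Z_x}\ge1$, and $|c_P|+a_P\le C_0$ for $P=Z_x$ and $P=Z_xZ_{x+1}$.
* **(H2) Weak short-range interaction.** $|c_P|+a_P\le\gamma^{|P|}$ for all other $P$.
* **(H3) Genericity.** $a_P\ge\exp(-\gamma^{-c}-|P|^{4/3})$ for all $P$.

The centres $c_P$ are otherwise arbitrary. Write $O(t)=e^{itH}Oe^{-itH}$. Let $\Delta_{x,r}(O)$ be the operator-norm distance from $O$ to the operators supported in $[x-r,x+r]$.

**Theorem 1.** *There are absolute constants $c,r_0>0$, and for each $C_0$ a number $\gamma_0>0$, such that the following holds under (H1)–(H3), for all $\gamma<\gamma_0$ and all $\Lambda$. Almost surely there are a unitary $U$, with $U^*HU$ diagonal, and integers $R_x$ whose distributions satisfy*
$$\mathbb P(R_x>r)\le\gamma^{\,c\left[1+(\log r/\log\gamma^{-1})^{7/6}\right]}\qquad(r\ge r_0).\tag{1}$$
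*They have the following properties, where $x\in\Lambda$, $r\ge R_x$, and $O$ is any operator at the site $x$ with $\|O\|\le1$.*

**(a) Quasi-local diagonalization.** *Both $\Delta_{x,r}(UOU^*)$ and $\Delta_{x,r}(U^*OU)$ are at most $\gamma^{cr}$. In particular, the $UZ_xU^*$ form a complete set of commuting, exponentially localized integrals of motion.*

**(b) Logarithmic light cone.** *For all $t\in\mathbb R$, $\ \Delta_{x,r}(O(t))\le(1+|t|)\,\gamma^{cr}$.*

**(c) Absence of thermalization.** *$\mathbb E\|UZ_xU^*-Z_x\|\le\gamma^c$. Consequently $\mathbb E\sup_t\|Z_x(t)-Z_x\|\le2\gamma^c$.*

**(d) Area law.** *Every eigenvector of $H$ has entanglement entropy at most $R_x$ across the bond $(x,x+1)$.*

By (1), every moment of $R_x$ is bounded uniformly in $x$ and $\Lambda$.

**Corollary 2.** *For the infinite chain, (b) holds with radii satisfying (1), and $\mathbb E\sup_t\|Z_x(t)-Z_x\|\le2\gamma^c$. Almost surely there is an automorphism of the quasi-local algebra that maps every $Z_x$ to a conserved quantity and that, together with its inverse, satisfies the bound in (a) with finite radii.*

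For example, Theorem 1 applies to
$$\sum_xh_xZ_x+J\sum_x\vec S_x\cdot\vec S_{x+1}+e^{-\gamma^{-c}}\sum_{P\notin\{Z_x\}}e^{-|P|^{4/3}}\xi_P\,P,\qquad|J|\le\gamma^2,$$
with $h_x,\xi_P$ independent and uniform on $[-1,1]$. This is the random-field Heisenberg chain, plus a term that is smaller than every power of $\gamma$ and decays faster than every exponential in its range. The XXZ chain of [1] with uniformly distributed strong disorder is covered in the same sense. The added term may be taken to conserve the particle number (Remark 12).

### 1.2 Previous results

Elgart and Klein [1] proved a logarithmic light cone for the infinite random XXZ chain, projected onto a fixed energy interval at the bottom of the spectrum. This followed work on the droplet spectrum [2,3]. These results concern zero energy density. At all energies, localization is known for chains that reduce to free fermions [4].

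For interacting chains at all energies, the strongest results were the following two.

* Imbrie [5] constructed a quasi-local diagonalization *assuming* "limited level attraction". This unproved hypothesis says that in a box of $n$ sites the minimal level spacing is below $\delta$ with probability at most $C^n\delta^\nu$.
* De Roeck, Giacomin, Huveneers and Prośniak [6] proved quasi-local diagonalization unconditionally, on a resonance-free event of probability at least $e^{-\gamma^{c}|\Lambda|}$. They deduced a power-law upper bound on the heat current.

Lieb–Robinson bounds with nonperturbatively small velocity or prefactor appear in [7,8]. Scardicchio and Sondhi [9] describe the central open question as "whether a generic, strongly disordered, short-range interacting system in one dimension can, for typical disorder realizations, be diagonalized by a quasi-local unitary in the thermodynamic limit". See also [10].

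Theorem 1 answers this question affirmatively, with "generic" in the sense of (H3). It has no energy cutoff, makes no spectral hypothesis, and holds with probability one. It does not follow by inserting (H3) into [5]: the randomness in (H3) directly guarantees level spacings only of order $e^{-n^{4/3}}$, far below the $C^{-n}$ required there.

There are two limitations. First, (H3) is used in the proof, so the strictly nearest-neighbour chain is not covered. Second, the tail (1) is superpolynomial but not exponential, so (b) is an almost sure bound, whereas the bound in [1] is exponential in expectation.

### 1.3 Method

We diagonalize $H$ by successive rotations, revealing the binary digits of the couplings as we go. Before each new batch of digits is revealed, we construct a majorant for every matrix element that the next Hamiltonian could have. The new digits make any given transition resonant with only a small probability $p$. By Markov's inequality in $\ell^s$, with $s$ small, the resonant part of the majorant is then smaller by a *large* power of $p$, except near rare points. This gain pays for all small denominators.

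Isolated groups of these rare points are diagonalized exactly. The set of spins mixed by this diagonalization is kept fixed over many steps, until the working precision resolves the tiny randomness in (H3). That randomness then splits the levels.

Alternating perturbative rotations with exact rotations of collared blocks comes from [5], in the tradition of [11]. Telescoping energy denominators to preserve locality appears in [5,6]. We also borrow fractional moments from [12], smooth frequency filters from [13], and the sprinkling idea from percolation theory. The island argument of Section 6 is adapted from [14] and goes back to Gács. The proof is self-contained, apart from two standard results quoted in Section 7 for (d) and Corollary 2.

## 2. Scales, digits and geometry

All intervals and neighbourhoods are taken inside $\Lambda$, and $|I|$ is the number of sites of $I$.

### 2.1 Scales

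Fix $q=2^{10}$, $k_0=12$ and $s=1/(200q)$. For $k\ge k_0$ put
$$\ell_k=q^k,\quad L_k=2^k\ell_k=\ell_k^{1.1},\quad\delta_k=e^{-\kappa\ell_k/100},\quad\rho_k=\delta_{k+1}^{2/3},\quad\kappa_k=\kappa(1+2^{1-k}q).$$
Here $\kappa$ is the largest integer with $\gamma\le\delta_{k_0}^{30}$. Thus $\kappa$ is comparable to $\log\gamma^{-1}$, and we take $c$ small enough that $\gamma^{-c}\le e^\kappa$. Note that $\delta_{k+1}=\delta_k^q$ and $\kappa\le\kappa_k\le2\kappa$.

We assume throughout that $\kappa$ is large. For any fixed $C,a>0$ this gives
$$C^{\ell_{k+1}}\le\delta_k^{-a}\quad\text{for all }k\ge k_0.\tag{2}$$
We use (2) without comment to absorb constants and powers of $L_{k+1}$.

Define $b_1=\kappa$, $b_{j+1}=\lfloor1.8\,b_j\rfloor$ and $b_j^*=\lceil1.5\,b_j\rceil$. Since
$$\gamma^{-c}+(8\ell_{b_j+1})^{4/3}\le\ell_{b_j}^{3/2}\le\log(1/\rho_k)\qquad(k\ge b_j^*),$$
hypothesis (H3) gives
$$a_P\ge\rho_k\qquad\text{if }|P|\le8\ell_{b_j+1}\text{ and }k\ge b_j^*.\tag{3}$$

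### 2.2 Digits

Bisect the range of $g_P$ repeatedly, possibly zero times, until the pieces have half-length at most $\rho_k$. Let $g_P^{(k)}$ be the midpoint of the piece containing $g_P$, and put $H^{(k)}=\sum g_P^{(k)}P$. Let $\mathcal F_k$ be the finite $\sigma$-algebra generated by the $g_P^{(k)}$, and let $\mathcal F_{k_0-1}$ be trivial.

The $\mathcal F_k$ increase. Given $\mathcal F_k$, the $g_P$ are independent and uniform on intervals. The interval for $g_P$ has length at least $\rho_k$ whenever $a_P\ge\rho_k$.

### 2.3 Bad points, cores and halos

At each level $k$, Section 4 will produce a set $\Sigma_k\subset\Lambda$ of *seeds*, where perturbation theory fails. The seeds determine sets $B_k^-\subset B_k$ of *bad points* and partitions $\mathcal P_k$ of $\Lambda$ into intervals called *cells*. A *$k$-interval* is an interval that is a union of cells of $\mathcal P_k$.

Initially $B_{k_0}^-=\emptyset$ and the cells are single sites. *Step $k$* leads from level $k$ to level $k+1$ as follows.

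1. Put $B_k=B_k^-\cup\Sigma_k$.
2. If $k=b_j$, an *island* is a nonempty set $C\subset B_k$ with $\operatorname{diam}C\le\ell_{k+1}$ and $\operatorname{dist}(C,B_k\setminus C)>\ell_{b_{j+1}}$. Its *core* $X$ is the smallest $k$-interval containing the $\ell_{k+1}$-neighbourhood of $C$. We obtain $B_{k+1}^-$ from $B_k$ by deleting all islands. If $k$ is not one of the $b_j$, put $B_{k+1}^-=B_k$.
3. A core born at step $b_j$ is *active* at the steps $b_j\le k\le b_j^*$. Its *halo* at such a step is the smallest $k$-interval containing its $\ell_{k+1}$-neighbourhood. We obtain $\mathcal P_{k+1}$ from $\mathcal P_k$ by merging each halo into one cell.

A core never changes, while its successive halos increase.

**Lemma 3.** *(i) The halos of step $k$ have at most $8\ell_{k+1}$ sites and are more than $L_{k+1}$ apart. Cells of $\mathcal P_k$ have at most $8\ell_k$ sites.*

*(ii) A $k$-interval with $n\ge64\ell_k$ sites has at least $n/2$ cells.*

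*Proof.* (i) By induction, a core born at step $b$ has at most $3\ell_{b+1}+1+16\ell_b\le4\ell_{b+1}$ sites. Its halo at step $k$ has at most $6\ell_{k+1}+16\ell_k\le8\ell_{k+1}$ sites. Distinct halos are more than $\ell_{b_{j+1}}-16\ell_{k+1}\ge L_{k+1}$ apart, because $1.1(b_j^*+1)\le b_{j+1}-1$.

(ii) The number of sites of the interval that lie in a halo of some step $i<k$ is at most
$$\sum_{k_0\le i<k}8\ell_{i+1}\Big(\frac n{L_{i+1}}+1\Big)\le\frac n4+16\ell_k\le\frac n2.$$
Every other site is a cell. ∎

## 3. Interactions and majorants

Fix a level $k$. A *$k$-interaction* $F$ assigns to each $k$-interval $I$ an operator $F_I$ supported in $I$. Put $F^J=\sum_{I\subset J}F_I$. Conversely, any family of operators $F^J$ supported in the $k$-intervals $J$ comes from a unique interaction:
$$F_J=F^J-F^{J'}-F^{J''}+F^{J'\cap J''}.\tag{4}$$
Here $J'$ and $J''$ are $J$ without its first and last cell respectively, and $F^\emptyset=0$. We may therefore define operations on interactions volume by volume. For example, $[F,\tilde F]^J=[F^J,\tilde F^J]$.

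A *transition* is a triple $\alpha=(I_\alpha,\sigma,\sigma')$ consisting of a $k$-interval and two configurations on it. Its *flips* are the sites where $\sigma\ne\sigma'$. It is *diagonal* if it has no flips. It is *short* if $|I_\alpha|\le L_k$, and *long* otherwise. Let $|\alpha|_k$ be the number of cells of $I_\alpha$. We write $\alpha\ni x$ if $x\in I_\alpha$, and say that $\alpha$ meets or avoids a set if $I_\alpha$ does.

With $e_\alpha=|\sigma\rangle\langle\sigma'|$, expand $F_I=\sum_{I_\alpha=I}F_\alpha e_\alpha$. Let $|F|$ denote the function $\alpha\mapsto|F_\alpha|$.

If $I_\alpha$ and $I_\beta$ intersect, then $e_\alpha e_\beta$ is either zero or the matrix unit of a transition $\alpha\beta$ on $I_\alpha\cup I_\beta$. For nonnegative functions on transitions, set
$$(M\circ N)_\nu=\sum_{\alpha\beta=\nu}(M_\alpha N_\beta+N_\alpha M_\beta).$$
Terms with disjoint supports commute, so $|[F,\tilde F]|\le|F|\circ|\tilde F|$. Define
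$$\|M\|_{k,\mu}=\Big(\sup_x\sum_{\alpha\ni x}\big(M_\alpha e^{\mu|\alpha|_k}\big)^s\Big)^{1/s},\qquad\|M\|_k=\|M\|_{k,\kappa_k}.$$
Since $s<1$, the quantity $\|\cdot\|^s_{k,\mu}$ is subadditive, and
$$\sum_{\alpha\ni x}M_\alpha e^{\mu|\alpha|_k}\le\|M\|_{k,\mu}.\tag{5}$$

**Lemma 4 (closure).** *If $\|N\|_k\le\delta_k^{-1/4}$, there is $M\ge N$, determined by $N$, with $\|M\|_k\le\delta_k^{-1/2}$ and $M\circ M\le\delta_k^{-1}M$ on short transitions.*

*Proof.* In a short product containing $x$, one factor contains $x$, and the other contains one of the at most $L_k$ sites of that factor. Hence $\|1_{\rm short}(M\circ M)\|_k^s\le4L_k\|M\|_k^{2s}$.

Iterate $M\mapsto N+\delta_k1_{\rm short}(M\circ M)$, starting from $N$. The iterates increase. They satisfy $\|M\|_k^s\le2\|N\|_k^s$, because $16L_k\delta_k^s\|N\|_k^s\le1$. Their limit has the required properties. ∎

Let $D$ be a real diagonal interaction, and put $\omega^J(\sigma,\sigma')=D^J(\sigma)-D^J(\sigma')$. Define the interaction $f(\operatorname{ad}D)F$ by multiplying the $(\sigma,\sigma')$ entry of each $F^J$ by $f(\omega^J(\sigma,\sigma'))$.

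**Lemma 5.** *For $f\in C^2(\mathbb R)$,*
$$|f(\operatorname{ad}D)F|\le\|f\|_\infty|F|+\|f'\|_\infty\,|D|\circ|F|+\|f''\|_\infty\,|D|\circ(|D|\circ|F|).$$

*Proof.* By linearity, let $F$ consist of one term $e_\alpha$, and put $I=I_\alpha$. The coefficient of $(J,\sigma,\sigma')$ in $f(\operatorname{ad}D)F$ vanishes unless $J\supset I$, the configurations extend those of $\alpha$, and $\sigma=\sigma'$ outside $I$. In that case, by (4), it is the signed sum of $f(\omega^{\tilde J})$ over those of the four intervals $\tilde J$ that contain $I$. Only terms of $D$ that meet $I$ contribute to these frequencies.

If $I=J$, the coefficient is $f(\omega^J)$.

If $I$ contains exactly one end cell of $J$, the coefficient has the form $f(\omega+u)-f(\omega)$. Here $u$ is the contribution of the terms of $D$ that meet $I$ and contain the other end cell. Thus $|u|$ is at most the corresponding entry of $|D|\circ|F|$.

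If $I$ contains neither end cell, the coefficient is
$$f(\omega+u+v+w)-f(\omega+u)-f(\omega+v)+f(\omega).$$
Here $u$, $v$, $w$ come from the terms that meet $I$ and contain only the first end cell, only the last, or both. This expression is bounded by $\|f'\|_\infty|w|+\|f''\|_\infty|u||v|$. Finally, $|w|$ is at most the entry of $|D|\circ|F|$, and $|u||v|$ is at most the entry of $|D|\circ(|D|\circ|F|)$. ∎

Regard $H$ as the $k_0$-interaction $H_I=\sum_{I(P)=I}g_PP$, and put $(M_*)_\alpha=e^{9\kappa-3\kappa|I_\alpha|}$. An interval of $n$ sites carries $4^n$ transitions and at most $4^n$ Pauli strings. Hence $\|M_*\|_{k_0}\le e^{9\kappa}\le\delta_{k_0}^{-1/4}$. Using $\min(\rho,a)\le\rho^{0.9}a^{0.1}$, we also obtain from (H1) and (H2)
$$|H|,\ |H^{(k)}|\le M_*,\qquad|H-H^{(k)}|,\ |H^{(k+1)}-H^{(k)}|\le\rho_k^{0.9}M_*.\tag{6}$$
On off-diagonal transitions, $|H^{(k_0)}_\alpha|\le(4\gamma)^{|I_\alpha|}\le\delta_{k_0}^{15}(M_*)_\alpha$.

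## 4. The construction

This section is deterministic: the construction succeeds for every value of the couplings.

### 4.1 The induction hypothesis

At level $k$ we have a positive function $M_k$ on transitions and, for each $k$-interval $J$, a unitary $U_k^J$ supported in $J$. For a $k_0$-interaction $\Psi$, define the $k$-interaction $\Theta_k\Psi$ by
$$(\Theta_k\Psi)^J=(U_k^J)^*\,\Psi^J\,U_k^J.$$
We require:

* **(A)** $\|M_k\|_k\le\delta_k^{-1/2}$, and $M_k\circ M_k\le\delta_k^{-1}M_k$ on short transitions.
* **(B)** $|\Theta_k\Psi|\le M_k$ whenever $|\Psi|\le M_*$.
* **(C)** $|\Theta_kH^{(k)}|\le\delta_k^{15}M_k$ on off-diagonal transitions that avoid $B_k^-$.
* **(D)** The $U_k^J$ are $\mathcal F_k$-measurable, while $M_k$, $\mathcal P_k$ and $B_k^-$ are $\mathcal F_{k-1}$-measurable.

At level $k_0$ take $U_{k_0}^J=1$, and obtain $M_{k_0}$ from $M_*$ by Lemma 4.

Let $D_k$ be the diagonal part of $\Theta_kH^{(k)}$, with frequencies $\omega_k^J$. Let $\alpha=(I,\sigma,\sigma')$ be short and off-diagonal, and suppose it avoids $B_k^-$.

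* Call $\alpha$ *resonant* if $|\omega_k^J(\sigma,\sigma')|\le\delta_k$ for some $J\in\{I,I',I'',I'\cap I''\}$ that contains all its flips.
* Call $\alpha$ *exempt* if all its flips lie in one core that is active at both steps $k-1$ and $k$.

Let $\mathcal R_k$ be the set of resonant transitions that are not exempt. The seeds are
$$\Sigma_k=\Big\{x:\sum_{\alpha\in\mathcal R_k,\ \alpha\ni x}\big(M_{k,\alpha}e^{\kappa_k|\alpha|_k}\big)^s>\delta_k^{1/8}\Big\}.\tag{7}$$
Call a transition *good* if it is short and avoids $B_k=B_k^-\cup\Sigma_k$. By (7),
$$\|M_k1_{\mathcal R_k}1_{\rm good}\|_k\le\delta_k^{1/(8s)}=\delta_{k+1}^{25}.\tag{8}$$

We now carry out step $k$. In Sections 4.2–4.5 we write $\delta,L,M,D$ for $\delta_k,L_k,M_k,D_k$.

### 4.2 The small rotation

Put $\langle F\rangle=\max_{\alpha\text{ good}}|F_\alpha|/M_\alpha$. The good coefficients of a commutator, or of $f(\operatorname{ad}D)F$, depend only on good coefficients of the inputs. We may therefore work in the normed space of interactions restricted to good transitions. By (A) and (B),
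$$\langle[F,\tilde F]\rangle\le\delta^{-1}\langle F\rangle\langle\tilde F\rangle,\qquad\langle D\rangle\le1.$$
Write $\Theta_kH^{(k)}=D+\tilde V$ and $\Theta_kH^{(k+1)}=D+V$. By (B), (C) and (6),
$$\langle\tilde V\rangle\le\delta^{15},\qquad\langle V-\tilde V\rangle\le\rho_k^{0.9}\le\delta^{15}.$$

Fix a smooth, real, even function $\chi$ supported in $[-1,1]$ and equal to 1 near 0. Let
$$\Pi=\chi(\operatorname{ad}D/\delta),\qquad\Gamma=f(\operatorname{ad}D),\qquad f(\omega)=\frac{1-\chi(\omega/\delta)}{\omega}.$$
By Lemma 5 and (A), both maps have norm at most $C\delta^{-5}\le\delta^{-6}$. For Hermitian $W$, the interaction $A=\Gamma W$ is anti-Hermitian, and $[A,D]=\Pi W-W$.

Let $A_i$ be the part of $A$ on good transitions whose left endpoint lies in $[iL,(i+1)L)$. It is supported in the *window* $[iL,(i+2)L)$. Windows of equal parity are disjoint. Let $A_{\rm e}$ and $A_{\rm o}$ be the sums of the $A_i$ over even and odd $i$. Consider the map
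$$\Phi_V(W)=e^{\operatorname{ad}A_{\rm o}}e^{\operatorname{ad}A_{\rm e}}(D+V)-D-[A,D],\qquad A=\Gamma W,$$
on the ball of Hermitian $W$ with $\langle W\rangle\le3\delta^{15}$.

On this ball, $\operatorname{ad}A_{\rm e}$ and $\operatorname{ad}A_{\rm o}$ have norm at most $\delta^{-7}\langle W\rangle\le3\delta^8$. Each term in the expansion of $\Phi_V(W)-V$ contains either at least two of these maps applied to $D$, or at least one applied to $V$. It follows that:

* $\langle\Phi_V(W)-V\rangle\le C\delta^{16}$;
* $\Phi_V(W)$ is $C\delta$-Lipschitz in $W$ and $\frac32$-Lipschitz in $V$.

So $\Phi_V$ has a unique fixed point $W$ in the ball, and this fixed point is 2-Lipschitz in $V$.

Take $A=\Gamma W$ at the fixed point, extended by zero to transitions that are not good. Put $G_k^J=e^{A_{\rm o}^J}e^{A_{\rm e}^J}$. Define $\tilde A$ and $\tilde G_k^J$ in the same way from $\tilde V$; these are $\mathcal F_k$-measurable. We have
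$$|A|,\ |\tilde A|\le\delta^8M,\qquad|A-\tilde A|\le2\delta^{-6}\rho_k^{0.9}M.\tag{9}$$
By (5) and (9), for $O$ supported in a set $S$,
$$\|GOG^*-O\|\le|S|\,\delta_k^7\,\|O\|\tag{10}$$
whenever $G$ is $G_k^J$, $\tilde G_k^J$, or the adjoint of either.

Now define, on all transitions,
$$F=e^{\operatorname{ad}A_{\rm o}}e^{\operatorname{ad}A_{\rm e}}\,\Theta_kH^{(k+1)}.$$
On good transitions the fixed point equation gives $F=D+\Pi W$, with $\langle\Pi W\rangle\le1$. By (4) and the support of $\chi$,
$$|F_\alpha|\le M_\alpha\,1_{\{\alpha\text{ resonant}\}}\qquad\text{for good off-diagonal }\alpha.\tag{11}$$

### 4.3 A majorant independent of the new digits

Let $M^{[i]}$ be the restriction of $\delta^8M$ to short transitions with left endpoint in $[iL,(i+1)L)$. Put
$$\mathcal T_iN=N+M^{[i]}\circ N+M^{[i]}\circ(M^{[i]}\circ N)+\cdots,\qquad M^+=\prod_{i\text{ odd}}\mathcal T_i\prod_{i\text{ even}}\mathcal T_i\ M,$$
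with each product taken in a fixed order. The $A_i$ of equal parity commute. Hence (9) gives
$$|e^{\operatorname{ad}A_{\rm o}}e^{\operatorname{ad}A_{\rm e}}\tilde F|\le M^+\qquad\text{whenever }|\tilde F|\le M.\tag{12}$$
We claim that, with $\mu=(\kappa_k+\kappa_{k+1})/2$,
$$\|M^+\|_{k,\mu}\le\delta^{-1}.\tag{13}$$

To see this, call $\sum_\beta(N_\beta e^{\mu|\beta|_k})^s$ the mass of $N$. Each $\mathcal T_i$ multiplies the mass by at most $(1-z)^{-1}$, where $z=2L(\delta^8\|M\|_k)^s\le\delta^s$.

Start from a single transition $\alpha$. Only windows meeting the $2L$-neighbourhood of $I_\alpha$ act nontrivially. There are at most $|I_\alpha|/L+7\le|\alpha|_k+7$ of them, and the result lives in the $4L$-neighbourhood of $I_\alpha$. The mass is thus multiplied by at most
$$2e^{2z|\alpha|_k}\le2e^{s(\kappa_k-\mu)|\alpha|_k}.$$
Summing over the $\alpha$ that meet $[x-4L,x+4L]$ gives $\|M^+\|_{k,\mu}^s\le2(8L+1)\|M\|_k^s$. This proves (13).

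### 4.4 Rotating the cores

Put $\ell=\ell_{k+1}$. Call a transition $\alpha$ *regular* if it is of one of two types:

1. $I_\alpha$ lies in the halo $Y$ of an active core $X$, and all flips of $\alpha$, if any, lie in $X$;
2. $\alpha$ is not of type 1, is diagonal, and avoids all active cores.

Call $\alpha$ *wide* if $I_\alpha$ shares at least $\ell$ sites with some halo of step $k$. Define
$$M^{\rm err}=M^+1_{\text{long or wide}}+M1_{\mathcal R_k}1_{\rm good}.$$
Then
$$|F_\alpha|\le M_\alpha^{\rm err}\qquad\text{if }\alpha\text{ avoids }B_{k+1}^-\text{ and is not regular.}\tag{14}$$

Indeed, by (12) we may assume that $\alpha$ is short and not wide. If it met $B_k$, it would meet an island. Not being wide, it would then lie in that island's core and be regular. So $\alpha$ is good. Similarly, if $\alpha$ meets an active core, it lies in that core's halo. Since $\alpha$ is not regular, it is therefore neither diagonal nor exempt. Now (11) gives (14).

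For an active core $X$ with halo $Y$, let $K_X=\sum F_\alpha e_\alpha$, summed over its transitions of type 1. This Hermitian operator commutes with $Z_y$ for $y\in Y\setminus X$. Thus
$$K_X=\sum_\eta K_X(\eta)\otimes|\eta\rangle\langle\eta|,$$
where $\eta$ runs over the configurations on $Y\setminus X$.

Enumerate the configurations on $X$. By a fixed rule, choose unitaries $Q_{X,k}(\eta)$ on $X$ such that $Q_{X,k}(\eta)^*K_X(\eta)Q_{X,k}(\eta)$ is diagonal with nondecreasing entries. For $(k+1)$-intervals $J$, put
$$Q_k^J=\prod_{\text{active }X\subset J}\ \sum_\eta Q_{X,k}(\eta)\otimes|\eta\rangle\langle\eta|,\qquad U_{k+1}^J=U_k^J\,(G_k^J)^*\,Q_k^J.\tag{15}$$
Note that $Q_k^J$ commutes with $Z_y$ for every $y$ outside the active cores.

### 4.5 Closing the induction

For a level-$k$ transition $\alpha$ and a level-$(k+1)$ transition $\beta$, write $\alpha\to\beta$ if:

* $I_\beta$ is the smallest $(k+1)$-interval containing $I_\alpha$, and
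* both configurations of $\beta$ agree with those of $\alpha$ outside the halos.

Conjugating $e_\alpha$ by $Q_k$ gives a combination of these $e_\beta$, with coefficients of modulus at most 1. Put $(\mathcal SN)_\beta=\sum_{\alpha\to\beta}N_\alpha$. By (B), (12) and the uniqueness in (4),
$$|\Theta_{k+1}\Psi|\le\mathcal SM^+\qquad\text{whenever }|\Psi|\le M_*.\tag{16}$$
The terms of $F$ of type 1 add up to the $K_X$, which become diagonal. The terms of type 2 stay diagonal. So (14) gives
$$|\Theta_{k+1}H^{(k+1)}|\le\mathcal SM^{\rm err}\quad\text{on off-diagonal transitions avoiding }B_{k+1}^-.\tag{17}$$

We next estimate $\mathcal S$. Each halo met by $\alpha$ multiplies the number of $\beta$ with $\alpha\to\beta$ by at most $4^{8\ell}$. If the halo shares at least $\ell$ sites with $I_\alpha$, then by Lemma 3 merging it removes at least $\ell/2-1$ cells. This more than compensates, since
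$$4^{8\ell}e^{-s\kappa(\ell/2-1)}\le e^{-s\kappa\ell/4}=\delta_{k+1}^{25s}.$$
At most two of the halos met by $\alpha$ share fewer than $\ell$ sites with $I_\alpha$. Therefore
$$\sum_{\beta:\,\alpha\to\beta}e^{s\kappa_{k+1}|\beta|_{k+1}}\le4^{16\ell}\,e^{s\mu|\alpha|_k},$$
with an additional factor $\delta_{k+1}^{25s}$ on the right if $\alpha$ is wide. The same factor is gained if $\alpha$ is long, because then
$$(\mu-\kappa_{k+1})|\alpha|_k\ge\kappa q2^{-k-1}\cdot L/2=\kappa\ell/4.$$

If $\alpha\to\beta$ and $\beta\ni x$, then $\alpha$ meets the new cell of $x$, which has at most $8\ell$ sites. Combining these facts with (2), (8) and (13) gives
$$\|\mathcal SM^+\|_{k+1}\le\delta_k^{-2},\qquad\|\mathcal SM^{\rm err}\|_{k+1}\le\delta_{k+1}^{24}.\tag{18}$$
Consequently
$$N=\mathcal SM^++\delta_{k+1}^{-15}\,\mathcal SM^{\rm err}$$
is positive and satisfies $\|N\|_{k+1}\le\delta_k^{-3}\le\delta_{k+1}^{-1/4}$. Let $M_{k+1}$ be obtained from $N$ by Lemma 4.

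Then (A) holds at level $k+1$, and (B) and (C) follow from (16) and (17). The function $N$ was built only from $M_k$, $\mathcal R_k$, $B_k$, the cells and the halos. All of these are $\mathcal F_k$-measurable, so (D) holds too. The induction is complete.

### 4.6 Locality at a fixed level

**Lemma 6.** *Let $r\ge64\ell_k$ be an integer, $J$ a $k$-interval, and $\|O\|\le1$.*

*(i) $\sum_{\alpha\ni x,\ |I_\alpha|>r}M_{k,\alpha}\le e^{-\kappa r/3}$.*

*(ii) If $O$ acts at $x\in J$, then $\Delta_{x,r}((U_k^J)^*OU_k^J)\le e^{-\kappa r/3}$.*

*(iii) Suppose $O$ is supported in an interval $S\subset J$. Then $U_k^JO(U_k^J)^*$ is within $e^{-\kappa r/3}$ of its normalized partial trace onto any set containing the $r$-neighbourhood of $S$.*

*Proof.* By (5), (A) and Lemma 3, the sum in (i) is at most $\delta_k^{-1/2}e^{-\kappa r/2}\le e^{-\kappa r/3}$.

For (ii), regard $O$ as an interaction with one term. By (4) and (B), $\Theta_kO$ lives on transitions containing $x$ and is bounded by $M_k$. Now apply (i).

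For (iii), let $P_y$ be a Pauli matrix at a site $y\in J$ at distance $n>r$ from $S$. The argument for (ii) gives
$$\|[U_k^JO(U_k^J)^*,P_y]\|=\|[O,(U_k^J)^*P_yU_k^J]\|\le2e^{-\kappa n/3}.$$
The normalized trace over $y$ is the average of the conjugations by the identity and the three Pauli matrices at $y$. It is a contraction, and it changes our operator by at most $2e^{-\kappa n/3}$. Sum over $y$. ∎

## 5. Resonances are unlikely

**Proposition 7.** *Let $k\ge k_0-1$ and fix an atom of $\mathcal F_k$. Let $(J,\sigma,\sigma')$ be a short, off-diagonal, non-exempt transition of level $k+1$ that avoids $B_{k+1}^-$. On the atom, the event $|\omega_{k+1}^J(\sigma,\sigma')|\le\delta_{k+1}$ is contained in an event that depends only on the $g_P$ with $I(P)\subset J$ and has conditional probability at most $\frac14\delta_{k+1}^{1/4}$.*

Suppose first that $k+1=k_0$, and let $x$ be a flip. The frequency is $\pm2g_{Z_x}^{(k_0)}$ plus a function of the other couplings in $J$. Its modulus is at most $\delta_{k_0}$ with probability at most $2\delta_{k_0}$, which suffices.

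For the rest of this section let $k\ge k_0$, write $\varepsilon=\delta_{k+1}$, and omit the superscript $J$ on unitaries. By Lemma 3, $J$ meets at most one halo of step $k$, and if it meets one it contains it. Let $X_{\rm a}$ be the corresponding active core, or the empty set if there is none.

### 5.1 Reduction to a matrix linear in the couplings

The unitary $\tilde U=U_k\tilde G_k^*$ is constant on the atom. Let $\pi_\sigma$ project onto the configurations that agree with $\sigma$ on $J\setminus X_{\rm a}$. Let $i$ be the position of $\sigma|_{X_{\rm a}}$ in the enumeration of Section 4.4, with $i=1$ if $X_{\rm a}$ is empty. Define $\lambda(\sigma)$ to be the $i$-th lowest eigenvalue of
$$\pi_\sigma\tilde U^*H^J\tilde U\pi_\sigma\quad\text{on }\operatorname{ran}\pi_\sigma.\tag{19}$$
This matrix depends linearly on the couplings in $J$.

**Lemma 8.** $|D_{k+1}^J(\sigma)-\lambda(\sigma)|\le\varepsilon/2$.

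*Proof.* Let $K$ be the sum of the regular terms of $F^J$. By (14) and (18), $\|F^J-K\|\le L_{k+1}\varepsilon^{24}\le\varepsilon^2$. Since $F^J$ is unitarily equivalent to $(H^{(k+1)})^J$, we also have $\|K\|\le\delta_k^{-1}$.

The operator $K$ commutes with $\pi=\pi_\sigma$. On $\operatorname{ran}\pi$ it equals the relevant $K_{X_{\rm a}}(\eta)$ plus a scalar, or just a scalar if $X_{\rm a}$ is empty. Its $i$-th eigenvalue there is therefore $\langle\sigma|Q_k^*KQ_k|\sigma\rangle$. This number is within $\varepsilon^2$ of $D_{k+1}^J(\sigma)$.

Put $w=G_k\tilde G_k^*$. Then $\tilde U^*(H^{(k+1)})^J\tilde U=w^*F^Jw$, so (6) gives
$$\|\tilde U^*H^J\tilde U-w^*Kw\|\le2\varepsilon^2.$$
By (9),
$$\zeta:=\|w-1\|\le\sum_{I_\alpha\subset J}|A_\alpha-\tilde A_\alpha|\le\delta_k^{-7}\varepsilon^{0.6}\le\varepsilon^{0.55}.$$

It remains to check that $w$ affects the eigenvalues only at second order. Put $v=\pi w\pi$ and $v'=(1-\pi)w\pi$. Then
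$$\pi w^*Kw\pi=v^*Kv+v'^*Kv',\qquad\|v'\|\le\zeta,\qquad v^*v=\pi-v'^*v'.$$
By polar decomposition, $v$ is within $\zeta^2$ of a unitary on $\operatorname{ran}\pi$. Thus $\pi w^*Kw\pi$ is within $3\zeta^2\|K\|$ of a unitary conjugate of $K|_{\operatorname{ran}\pi}$. By Weyl's inequality, the total error is at most $3\varepsilon^2+3\varepsilon^{1.1}\delta_k^{-1}\le\varepsilon/2$. ∎

It now suffices to bound the conditional probability of
$$\Omega=\{|\lambda(\sigma)-\lambda(\sigma')|\le2\varepsilon\},$$
which depends only on the couplings in $J$.

### 5.2 Perturbations that act on a core

**Lemma 9.** *Let $X\subset J$ be a core born at step $b=b_j$, with $b_j^*\le k$. Let $Y_0$ and $Y$ be its first and last halos. Suppose $Y$ is disjoint from all cores born at steps in $(b,k]$. Let $p_\eta$ project onto a configuration $\eta$ on $Y\setminus X$.*

*There is a linear map $E\mapsto T(E)$, constant on the atom, from Hermitian operators on $X$ to Hermitian operators on $Y_0$, with $\|T(E)\|\le\|E\|$ and the following property. If $E$ is diagonal, or if $k=b_j^*$, then*
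$$\|(\tilde U^*T(E)\tilde U-E)\,p_\eta\|\le\tfrac12\|E\|.$$

*Proof.* By (15),
$$\tilde U=U_bR,\qquad R=G_b^*Q_b\cdots G_{k-1}^*Q_{k-1}\tilde G_k^*.$$
Put
$$\hat Q=Q_{X,b}(\eta)\,Q_{X,b+1}(\eta)\cdots Q_{X,m}(\eta),\qquad m=\min(b_j^*,k-1),$$
where $\eta$ is restricted to the appropriate halo in each factor. This unitary acts only on $X$. Let $E'=\hat QE\hat Q^*$.

Conjugate $E'p_\eta$ by the factors of $R$ in turn, discarding at each stage the error made by a small rotation. There are three kinds of factors.

* A rotation of the core $X$ removes one factor from $\hat Q$.
* Rotations of other cores have no effect. Those born at step $b$ have halos disjoint from $Y$. Later ones occur only if $k>b_j^*$, and by then the operator has become the diagonal operator $Ep_\eta$, supported outside their cores.
* By (10), the small rotation of step $i$ makes an error of at most $|Y|\delta_i^7\|E\|$.

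Hence $\|R^*E'p_\eta R-Ep_\eta\|\le2|Y|\delta_b^7\|E\|$. Applying this also with $E=1$, and using $|Y|\le\ell_b^2$, we get
$$\|(R^*E'R-E)p_\eta\|\le4\ell_b^2\delta_b^7\|E\|\le\tfrac14\|E\|.$$
Let $T(E)$ be the normalized partial trace of $U_bE'U_b^*$ onto $Y_0$. By Lemma 6(iii), it differs from $U_bE'U_b^*$ by at most $\frac14\|E\|$. Only rotations of steps before $k$ enter its definition, so it is constant on the atom. ∎

Since $T(E)$ lives on the *first* halo, (3) applies to every Pauli string occurring in it.

We use an elementary fact. Let $g$ be uniform in a box whose sides are at least $\rho$ in every coordinate where the vector $t=(t_P)$ is nonzero. Suppose a measurable set meets each line $y\mapsto g+yt$ in a set of parameters of measure at most $m$. Then
$$\text{the set has probability at most }\ \frac m\rho\sum_P|t_P|.\tag{20}$$
To prove this, parametrize the box by $y$ and the point where the line enters it. Entry through the face normal to coordinate $P$ has Jacobian $|t_P|$, and that face has area at most the volume divided by $\rho$.

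We apply (20) with $t$ the vector of Pauli coefficients of an operator $T$. A scalar part of $T$ does not affect eigenvalue differences and is ignored. If $T$ is supported on $n$ sites, then $\sum|t_P|\le4^n\|T\|$.

### 5.3 Proof of Proposition 7

**Case 1: some flip lies outside $X_{\rm a}$.** For each such flip, consider the birth step of the last core that contains it, among those born by step $k$. Take the value $-\infty$ if there is no such core. Choose a flip $x\notin X_{\rm a}$ for which this value is smallest.

If $x$ lies in no core, then $Z_x$ commutes with all the core rotations. By (10), $\|\tilde U^*Z_x\tilde U-Z_x\|\le\frac12$. Put $T=Z_x$.

Otherwise let $X$ be the last core containing $x$. It is no longer active; let $Y$ be its last halo. At all later levels $Y$ lies in a single cell, so $Y\subset J$. A later core meeting $Y$ would contain $Y$, and hence $x$. Thus $Y$ is disjoint from all later cores, including $X_{\rm a}$. The sites of $Y\setminus X$ therefore have a smaller value than $x$, so none of them is a flip. This means that $\sigma$ and $\sigma'$ have a common restriction $\eta$ to $Y\setminus X$. Put $T=T(Z_x)$, using Lemma 9 with this $\eta$.

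In both situations, the compression of $\tilde U^*T\tilde U$ to $\operatorname{ran}\pi_\sigma$ is within $\frac12$ of the scalar $\sigma_x$. Its compression to $\operatorname{ran}\pi_{\sigma'}$ is within $\frac12$ of $-\sigma_x$. By Weyl's inequality, $\lambda(\sigma)-\lambda(\sigma')$ is monotone along $H^J+yT$, with slope at least 1 in modulus. Now (20), together with (H1) or (3), gives
$$\mathbb P(\Omega\mid\mathcal F_k)\le4\varepsilon\cdot4^{8\ell_{k+1}}/\rho_k.\tag{21}$$

**Case 2: all flips lie in $X=X_{\rm a}$.** The transition is not exempt, so $k$ is the last active step $b_j^*$ of $X$. Here $\pi_\sigma=\pi_{\sigma'}=:\pi$. We identify its range with the Hilbert space of $X$, of dimension $d=2^{|X|}$.

By Lemma 9, the linear map $E\mapsto\pi\tilde U^*T(E)\tilde U\pi$ is within $\frac12$ of the identity map. It is therefore invertible. So for every Pauli string $E$ on $X$ there is an operator $T_E$ on $Y_0$ with
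$$\pi\tilde U^*T_E\tilde U\pi=E,\qquad\|T_E\|\le2.$$

Let $\mathsf K$ be the matrix (19). On $\Omega$, two consecutive eigenvalues of $\mathsf K$ satisfy $\lambda_{i+1}-\lambda_i\le2\varepsilon$. Let $u,v$ be corresponding orthonormal eigenvectors. By orthogonality of the Pauli strings,
$$\sum_E\big(\langle v,Ev\rangle-\langle u,Eu\rangle\big)^2=2d.$$
Hence $|\langle v,Ev\rangle-\langle u,Eu\rangle|\ge1/d$ for some $E$.

Let $\phi_i(\mathsf K)$ be the sum of the top $d-i$ eigenvalues. It equals the maximum of $\operatorname{tr}(p\mathsf K)$ over projections $p$ of rank $d-i$. Put $h=4d\varepsilon$. Test one of $\mathsf K\pm hE$ with the optimal $p$ for $\mathsf K$, and the other with $p-vv^*+uu^*$. With the right choice of signs, this gives
$$\phi_i(\mathsf K+hE)+\phi_i(\mathsf K-hE)-2\phi_i(\mathsf K)\ge h/d-2\varepsilon=2\varepsilon.\tag{22}$$

Now fix $i$ and $E$. The left side of (22) is unchanged by adding a scalar to $\mathsf K$. The function $\varphi(y)=\phi_i(\mathsf K+yE)$ is convex and $d$-Lipschitz. Its second difference is therefore nonnegative, and
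$$\int_{\mathbb R}\big[\varphi(y+h)+\varphi(y-h)-2\varphi(y)\big]\,dy=h^2\big(\varphi'(\infty)-\varphi'(-\infty)\big)\le2dh^2.$$
So on each line in the direction $T_E$, inequality (22) holds on a set of measure at most $16d^3\varepsilon$. Apply (20) and (3), and sum over the at most $d^3$ pairs $(i,E)$:
$$\mathbb P(\Omega\mid\mathcal F_k)\le32\,d^6\,4^{|Y_0|}\,\varepsilon/\rho_k.\tag{23}$$

Both (21) and (23) are at most $C^{\ell_{k+1}}\varepsilon^{1/3}$, which is at most $\frac14\varepsilon^{1/4}$ by (2). ∎

## 6. Bad points are sparse

**Lemma 10.** *Let $(x_i,n_i)$ be finitely many pairs of a site and a level. Suppose $|x_i-x_{i'}|\ge\ell_{n_i}$ whenever $i\ne i'$ and $n_i=n_{i'}$. Then*
$$\mathbb P(x_i\in\Sigma_{n_i}\text{ for all }i)\le\prod_ie^{-\kappa2^{n_i}}.$$

*Proof.* Condition on $\mathcal F_{k-1}$. By (D), the weights in (7) are then fixed. By Proposition 7, each event $\{\alpha\in\mathcal R_k\}$ lies in an event of probability at most $\delta_k^{1/4}$ that depends only on the couplings in $I_\alpha$.

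Use these larger events in (7), and apply Markov's inequality. This shows that $\{x\in\Sigma_k\}$ lies in an event of probability at most
$$\delta_k^{1/4-1/8}\|M_k\|_k^s\le\delta_k^{1/10},$$
which depends only on the couplings inside $(x-L_k,x+L_k)$.

Among $m$ sites that are at least $\ell_k$ apart, we can select $m/2^{k+1}$ or more that are at least $2L_k$ apart. Their events are conditionally independent. So all $m$ sites are seeds of level $k$ with conditional probability at most
$$\delta_k^{\,m/(10\cdot2^{k+1})}\le e^{-m\kappa2^k}.$$
Since $\Sigma_k$ is $\mathcal F_k$-measurable, the lemma follows by conditioning successively, starting from the highest level. ∎

**Lemma 11.** *For $j\ge1$ and every $x$, $\ \mathbb P(x\in B_{b_j})\le\exp\big(-\kappa(2^j+100\cdot1.8^j)\big)$.*

*Proof.* A point of $B_{b_1}$ is a seed of some level at most $b_1$. A point $x\in B_{b_{j+1}}$ is either a seed of a level in $(b_j,b_{j+1}]$, or a point of $B_{b_j}$ that lies in no island. In the second case, the points of $B_{b_j}$ within $\frac12\ell_{b_j+1}$ of $x$ do not form an island. Hence there is $y\in B_{b_j}$ with
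$$\tfrac12\ell_{b_j+1}<|x-y|\le2\ell_{b_{j+1}}.\tag{24}$$

Iterating, we attach to $x\in B_{b_j}$ a binary tree with root $(x,j)$. A node $(x',i+1)$ is either a leaf labelled by a level in $(b_i,b_{i+1}]$, or has two children $(x',i)$ and $(y',i)$ satisfying (24) with index $i$. Nodes $(x',1)$ are leaves labelled by a level at most $b_1$. Every leaf is a seed of its level.

In any tree obeying these distance constraints, the descendants of $(x',i)$ lie within $4\ell_{b_i}$ of $x'$. Two leaves with the same level $k$ descend from two siblings with some index $i$ such that $b_i\ge k$. Their distance is at least $\frac12\ell_{b_i+1}-8\ell_{b_i}\ge\ell_k$. So Lemma 10 applies to the leaves.

Give each possible tree the weight $\prod_{\rm leaves}e^{-\kappa2^{\rm level}}$. Let $z_j$ be the supremum over $x$ of the total weight of the trees rooted at $(x,j)$. Then $\mathbb P(x\in B_{b_j})\le z_j$, and
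$$z_1\le2e^{-4096\kappa},\qquad z_{j+1}\le2e^{-\kappa2^{b_j+1}}+4\ell_{b_{j+1}}z_j^2.$$
We have $\ell_{b_{j+1}}\le\exp(7\kappa\,1.8^j)$ and $b_j+1\ge\kappa+j$. The claimed bound follows by induction, since $200-7>180$. ∎

## 7. Proof of Theorem 1

From now on all unitaries refer to the volume $J=\Lambda$. We decrease the absolute constant $c$ as needed; doing so only strengthens (H3).

### The radii

Call $x$ *quiet at level $k$* if no point of $B_k$ and no halo of step $k$ lies within distance $\ell_{k+1}$ of $x$. Let $k(x)\ge k_0$ be the least level from which on $x$ is always quiet. Put
$$R_x=\ell_{k(x)+1},\qquad r_0=\ell_{k_0+1}.$$

Suppose $x$ is not quiet at a level $k\in[b_j,b_{j+1})$, with $j\ge1$. Then a point of $B_{b_j}\cup B_{b_{j+1}}$ lies within $9\ell_{b_{j+1}}$ of $x$. If $x$ is not quiet at a level $k<b_1$, a point of $B_{b_1}$ lies within $\ell_{b_1}$ of $x$. Setting $b_0=k_0$, Lemma 11 and a union bound give
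$$\mathbb P\big(k(x)>b_j\big)\le e^{-\kappa2^j}\qquad(j\ge0).\tag{25}$$

Given $r\ge r_0$, choose $k$ and $j$ with $\ell_{k+1}\le r<\ell_{k+2}$ and $b_j\le k<b_{j+1}$. Then $R_x>r$ implies $k(x)>b_j$. Since $k\le\kappa\,1.8^j$ and $1.8^{7/6}<2$, we have $2^j\ge\max\{1,(k/\kappa)^{7/6}\}$. As $k$ is comparable to $\log r$ and $\kappa$ to $\log\gamma^{-1}$, this proves (1).

### The unitary

By (25), almost surely there are no bad points and no halos in $\Lambda$ for all large $k$. For such $k$, (9) and (15) give $\|U_{k+1}-U_k\|\le|\Lambda|\delta_k^7$. By (C), the off-diagonal part of $U_k^*H^{(k)}U_k$ has norm at most $|\Lambda|\delta_k^{14}$. Hence $U=\lim U_k$ exists and $U^*HU$ is diagonal.

For (a) and (b), fix $r\ge R_x$ and choose $k\ge k(x)$ with $\ell_{k+1}\le r<\ell_{k+2}$. Then
$$\delta_k\le e^{-\kappa r/(100q^2)}\le\gamma^{cr}.$$
Put $m=\ell_{k+1}/4=256\,\ell_k$, so that $e^{-\kappa m/3}\le\delta_k^{14}$.

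### Proof of (a)

For $i\ge k$ the unitary $Q_i$ commutes with $O$. So (10) gives
$$\|UOU^*-U_kOU_k^*\|\le2\delta_k^7.\tag{26}$$
Together with Lemma 6(iii), this yields $\Delta_{x,r}(UOU^*)\le\delta_k$.

Next let $O_i=U_i^*OU_i$. By Lemma 6(ii), $O_k$ is within $\delta_k^{14}$ of an operator $O'$ supported in $[x-m,x+m]$. This operator commutes with $Q_k$, because $x$ is quiet. By (10), $\|O_{k+1}-O_k\|\le\delta_k^6$. The same argument applies at every later level. Hence $\|U^*OU-O'\|\le\delta_k$.

### Proof of (b)

Let $\hat H=\Theta_kH$. By (B), (C) and (6), $|\hat H|\le M_k$ everywhere, and $|\hat H|\le2\delta_k^{15}M_k$ on off-diagonal transitions that avoid $B_k$.

Let $\hat D$ be the sum of the diagonal terms of $\hat H$ on intervals of at most $m$ sites. These terms commute with one another. Therefore
$$O'_t=e^{it\hat D}O'e^{-it\hat D}$$
is supported in $[x-2m,x+2m]$ for all $t$.

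Consider a term of $\hat H$ that is not included in $\hat D$ and meets this interval. Either it has more than $m$ sites, or it is off-diagonal and lies in $[x-3m,x+3m]$, in which case it avoids $B_k$. By (5) and Lemma 6(i), these terms have total norm at most $3(4m+1)\delta_k^{14}\le\delta_k^{13}$. Duhamel's formula gives
$$\|U_k^*O(t)U_k-O'_t\|\le\delta_k^{14}+4|t|\,\delta_k^{13}.$$
By Lemma 6(iii), $U_kO'_tU_k^*$ is within $2\delta_k^{14}$ of an operator supported in $[x-3m,x+3m]$. Since $3m\le r$, we conclude that $\Delta_{x,r}(O(t))\le(1+|t|)\delta_k$.

### Proof of (c)

By (25), $k(x)=k_0$ with probability at least $1-e^{-\kappa}$. On that event, (26) gives $\|UZ_xU^*-Z_x\|\le2\delta_{k_0}^7$. This proves the first bound. The second follows because $UZ_xU^*$ is conserved.

### Proof of (d)

The discriminant of $H$ is a nonzero polynomial in the couplings. So the spectrum is almost surely simple, and the eigenvectors are the $U|\sigma\rangle$.

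We use the small incremental entangling theorem [15]. It states that a Hamiltonian term $h$, coupling two subsystems of dimension at most $d$ on opposite sides of a cut, changes the entanglement entropy of any pure state at a rate of at most $C\|h\|\log d$. The constant $C$ is absolute, and arbitrary ancillas are allowed.

Apply the factors of $U_n$ to the product state $|\sigma\rangle$, one at a time. By (9), $G_k^*$ changes the entropy across $(x,x+1)$ by at most $CL_k\delta_k^7$. The factor $Q_k$ changes it only if a halo contains both $x$ and $x+1$. This requires $k<k(x)$, and the change is then at most $16\ell_{k+1}\log2$. The total is at most $1+12\ell_{k(x)}\le R_x$. Letting $n\to\infty$ completes the proof of Theorem 1. ∎

### Proof of Corollary 2

Apply the theorem to $\Lambda_n=[-n,n]$, obtaining unitaries $U^{(n)}$ and radii $R_x^{(n)}$. For exponentially decaying interactions, the finite-volume dynamics of each local observable converges in norm to the infinite-volume dynamics [16].

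Thus (b) holds for the infinite chain with $R_x=\liminf_nR_x^{(n)}$. Fatou's lemma gives (1) for these radii, and also the bound on $\mathbb E\sup_t\|Z_x(t)-Z_x\|$.

Fatou's lemma further shows that, almost surely, $\sum_{x\in\Lambda_n}2^{-|x|}R_x^{(n)}$ stays bounded along some subsequence. By (a), along that subsequence the conjugates of each single-site operator by $U^{(n)}$ and by its inverse lie in norm-compact sets. A diagonal argument produces two mutually inverse limiting automorphisms. The bounds in (a) and the conservation of $U^{(n)}Z_x(U^{(n)})^*$ pass to the limit. ∎

**Remark 12 (particle number conservation).** Theorem 1 also holds for $H=\sum g_P\bar P$, where $\bar P$ is the average of $P$ over global rotations about the $z$-axis. The proof needs three changes.

1. Choose $Q_{X,k}(\eta)$ to preserve the magnetization of $X$, ordering the eigenvalues within each sector. Then $W$ and all the rotations conserve magnetization, and only magnetization-conserving transitions need be counted as resonant.
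2. In Section 5, let $\pi_\sigma$ also fix the magnetization of $X_{\rm a}$, and let $i$ be the position of $\sigma|_{X_{\rm a}}$ within its sector.
3. In Case 2, use operators $E$ on that sector, extended by zero, and replace Pauli strings by their compressions to the sector.

Every direction $T$ used in Section 5 then conserves magnetization. Hence $T=\sum t_PP=\sum t_P\bar P$, and all estimates are unchanged.
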